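\documentclass[12pt]{article}

\usepackage{amsthm,amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage[top=1in, bottom=1in, left=1.3in, right=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\title{A determinant estimate for the Green function and dimension drop on polyhedral complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We bound the minors of the Green function of a finitely supported random walk on a hyperbolic group in terms of the conformal dimension of its boundary. We apply this bound to hyperbolic groups acting geometrically on geodesically complete CAT(0) complexes. On a piecewise hyperbolic complex in which some link has a component of diameter larger than $\pi$, the harmonic measure of every finitely supported non-degenerate random walk has smaller dimension than the boundary. No further hypothesis on the group is needed, and it may have property (T). We obtain the same conclusion on all piecewise Euclidean complexes and all polyhedral manifolds of dimension at least two, and on all right-angled hyperbolic buildings.

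\medskip \noindent {\bf AMS2020:} Primary 60J50, 60B15, 20F67, 37F35.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a group $\Gamma$ acting geometrically (that is, properly, cocompactly and by isometries) on a Gromov hyperbolic space $X$, and a finitely supported random walk on $\Gamma$. The entropy $h$ of the walk, its speed $\ell$ in $X$, and the exponential growth rate $v$ of the orbits satisfy Guivarc'h's inequality
\[h \le \ell v.\]

For a visual metric with parameter $\epsilon$, the harmonic measure of the walk has dimension $h/(\epsilon\ell)$ and $\partial X$ has dimension $v/\epsilon$ (see \cite{bhm2}, \cite{tanaka} and \cite{coornaert}). Accordingly, one says that there is \emph{dimension drop} when $h<\ell v$. In this case the harmonic measure is singular with respect to the Patterson--Sullivan measure. The simple random walk on a regular tree shows that equality can occur.

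Carrasco, Lessa and Paquette \cite{clp} established dimension drop for simple random walks on regular tessellations of $\HH^2$ of large degree, and raised the question for all cocompact Fuchsian groups. The Fuchsian case was settled recently by B\'enard \cite{benard} and by Kosenko and Tiozzo \cite{kt}. Bogachev \cite{bogachev} extended it to the cocompact lattices of $\HH^n$ which have a convex cocompact subgroup of codimension one. For word metrics, Gou\"ezel, Math\'eus and Maucourant \cite{gmm} had shown earlier that dimension drop holds unless $\Gamma$ is virtually free.

These arguments use either the symmetries of $\HH^n$ or the fact that a word metric takes integer values. Neither is available on the singular spaces from which many hyperbolic groups are constructed, such as polygonal complexes, cube complexes, and branched covers of hyperbolic manifolds. Such spaces are the subject of this article.

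In Part \ref{determinantpart} we show that the $k\times k$ minors of the normalized Green function, taken between two disjoint regions at infinity, satisfy
\[\left|\det\left(\frac{G(x_i,y_j)}{G(x_i,e)G(e,y_j)}\right)\right| \le C^k\,k!\,\exp\left(-ck^{q/(q-1)}\right)\]
for every $q>1$ which exceeds the conformal dimension of $\partial X$ (Theorem \ref{determinanttheorem}).

In Part \ref{equalitypart} we show that if $h=\ell v$ then this estimate passes to the kernel $e^{2v(\xi|\eta)}$ on $\partial X$, which no longer involves the walk (Theorem \ref{criterion}).

In Part \ref{polyhedralpart} we prove our main result (Theorem \ref{maintheorem}). If $X$ is a geodesically complete CAT(0) polyhedral complex of dimension at least two, then every finitely supported non-degenerate walk, symmetric or not, has dimension drop in each of the following cases:
\begin{enumerate}
\item some link has a connected component of diameter larger than $\pi$;
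\item the cells are Euclidean;
\item $X$ contains a copy of $\HH^n$, and $\partial X$ has conformal dimension less than $n$;
\item $X$ is a hyperbolic building, and $\Gamma$ has a wall.
\end{enumerate}

The first case is the central one. It asks for a single point of concentrated negative curvature, from which we produce triangular minors that are too large. Together, the first three cases settle the problem for all closed nonpositively curved polyhedral manifolds with hyperbolic fundamental group (Corollary \ref{manifoldcorollary}).

The list is not exhaustive. The complexes left over are piecewise hyperbolic, and all components of their links have diameter at most $\pi$. When the links of positive dimension are connected, this means that they are spherical buildings (see \cite{charney-lytchak}). The typical case which remains open is a Kazhdan lattice of a hyperbolic building. Nor do we treat smooth metrics of variable curvature.

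\part{A determinant estimate for the Green function\label{determinantpart}}

A walk with bounded steps cannot jump over a sufficiently thick separating set, so its Green function factors through any such set. Kosenko and Tiozzo \cite{kt}, and then Bogachev \cite{bogachev}, exploit this for a separating set on which a subgroup acts cocompactly. Groups with property (T) have no sets of this kind.

We use bounded steps in a different way, which is available in every hyperbolic group. An identity of Fomin \cite{fomin} expresses a $k\times k$ minor of the Green function in terms of $k$ disjoint paths. Only a few disjoint paths can follow a geodesic. The others must make long detours, and long detours are unlikely.

\section{Preliminaries}

\subsection{Gromov products and shadows}

Throughout, $X$ is a proper CAT(0) space which is Gromov hyperbolic, $\Gamma$ is a non-elementary group acting geometrically on it, and $o\in X$ is a base point. We write $|g|=d(o,go)$. We say that $g\in\Gamma$ is near a boundary point, or converges to it, when this holds for $go$. The letters $c$ and $C$ denote positive constants which may change from line to line, and $\approx$ denotes equality up to bounded factors.

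The Gromov product of $x,y\in X$ is $(x|y)=\frac12(d(o,x)+d(o,y)-d(x,y))$. For distinct $\xi,\eta\in\partial X$ we set
\[b_\xi(x)=\lim_{y\to\xi}\left(d(x,y)-d(o,y)\right),\qquad (\xi|\eta)=-\frac12\min_X\,(b_\xi+b_\eta).\]
The minimum is attained along any geodesic joining $\xi$ and $\eta$. Hence $(\xi|\eta)\ge0$, with equality if such a geodesic contains $o$. We add a subscript when another base point is used.

We will need two elementary facts:
\begin{gather}
(\xi|\eta)\ge (x|y)\quad\text{for all }x\in[o,\xi)\text{ and }y\in[o,\eta),\label{monotone}\\
\lim_{x\to\xi}\left(d(o,x)-b_\eta(x)\right)=2(\xi|\eta).\label{productlimit}
\end{gather}
The first follows by evaluating $b_\xi+b_\eta$ at $x$. For the second, write $b_\eta(x)=\min_z(b_\eta(z)+d(x,z))$. The minimum is attained all along the ray $[x,\eta)$, which meets a fixed compact set as $x\to\xi$, so one may pass to the limit inside the minimum.

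The shadow $O_R(x)$ is the set of $\xi$ such that $[o,\xi)$ meets the closed ball of radius $R$ about $x$, and $O_R(g)=O_R(go)$. For large $R$ it lies between two visual balls with radii comparable to $e^{-\epsilon d(o,x)}$.

\subsection{Green function and Martin kernel}

Let $\mu$ be a probability on $\Gamma$ whose support $S$ is finite and generates $\Gamma$ as a semigroup; this is what we mean by non-degenerate. Let $p_n(x,y)=\mu^{*n}(x^{-1}y)$, and define
\[G(x,y)=\sum_{n\ge0}p_n(x,y),\qquad \Theta(x,y)=\frac{G(x,y)}{G(x,e)G(e,y)}.\]
The walk started at $e$ converges almost surely to a point of $\partial X$. The distribution $\nu$ of this point is the harmonic measure, and it has no atoms. Since $\Gamma$ is non-amenable, there is $\beta<1$ with $p_n(e,e)\le\beta^n$ for all $n$ (see \cite[Section 12]{woess}).

The following results go back to Ancona. Proofs which do not assume symmetry of $\mu$ are given in \cite{gouezel}.

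\begin{theorem}[Ancona inequalities]\label{ancona}
The Green function has the following properties.
\begin{enumerate}
\item For each $R$ one has $\Theta(x,y)\approx1$ on the set of pairs with $(xo|yo)\le R$.
\item If the segments $[xo,x'o]$ and $[yo,y'o]$ are at distance $T\ge C$, then
\[\left|\log\frac{\Theta(x,y)\Theta(x',y')}{\Theta(x,y')\Theta(x',y)}\right|\le Ce^{-cT}.\]
\item The limit $K(g,\xi)=\lim_{y\to\xi}G(g,y)/G(e,y)$ exists, is positive and continuous in $\xi$, and is the density of $g\nu$ with respect to $\nu$.
\end{enumerate}
\end{theorem}

\subsection{Conformal dimension}

The (Ahlfors regular) conformal dimension $Q$ of $\partial X$ is the infimum of the dimensions of the Ahlfors regular metrics which are quasisymmetric to a visual metric. It is finite, and it equals $n-1$ for $X=\HH^n$. We use it only through the following observation, due to Bourdon and Pajot \cite{bourdon-pajot}.

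\begin{lemma}[Separating functions]\label{separating}
Let $q>Q$, and let $U,V\subset\partial X$ be disjoint compact sets. There is a function $t:\Gamma\to[0,1]$, equal to $0$ near $U$ and to $1$ near $V$, such that
\[\nabla t(z)=\max_{s\in S}|t(zs)-t(z)|\]
belongs to $\ell^q(\Gamma)$.
\end{lemma}
\begin{proof}
Fix a metric as in the definition of $Q$, with dimension $Q'<q$. Take a Lipschitz function $\partial X\to[0,1]$ equal to $0$ near $U$ and to $1$ near $V$, and let $t(z)$ be its value at some point of $O_R(z)$. Then $\nabla t(z)\le C\diam O_{R'}(z)$ for a fixed $R'$.

By quasisymmetry, shadows are comparable to balls and their diameters decay exponentially in $|z|$. The shadows with $n\le|z|<n+1$ have bounded overlap. By Ahlfors regularity, the $Q'$-th powers of their diameters therefore have a sum which is bounded independently of $n$. Since $q>Q'$, the $q$-th powers are summable over $\Gamma$.
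\end{proof}

\subsection{Fomin's identity}

The weight $w(\pi)$ of a finite path $\pi$ is the product of its transition probabilities. Its loop erasure $\mathrm{LE}(\pi)$ is obtained by removing the loops of $\pi$ in the order in which they appear. It is a self-avoiding path with the same endpoints, all of whose steps are steps of $\pi$.

For a finite set $F\subset\Gamma$, let $G_F(x,y)$ be the total weight of the paths from $x$ to $y$ in $F$. The next statement is \cite[Theorem 6.1]{fomin}.

\begin{theorem}[Fomin's identity]\label{fomin}
For $x_1,\ldots,x_k,y_1,\ldots,y_k\in F$ one has
\[\det\left(G_F(x_i,y_j)\right)=\sum_{\sigma}\sgn(\sigma)\sum w(\pi_1)\cdots w(\pi_k).\]
Here $\sigma$ ranges over permutations, and the inner sum is over paths $\pi_i$ from $x_i$ to $y_{\sigma(i)}$ in $F$ such that $\pi_j\cap\mathrm{LE}(\pi_i)=\emptyset$ whenever $i<j$.
\end{theorem}

\section{Determinant estimate}

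\begin{theorem}[Determinant estimate]\label{determinanttheorem}
Let $q>\max(1,Q)$, and let $U,V\subset\partial X$ be disjoint compact sets. There exist neighborhoods $U',V'$ of $U,V$ in $\Gamma\cup\partial X$ and constants $c,C>0$ such that
\[\left|\det\left(\Theta(x_i,y_j)\right)\right|\le C^k\,k!\,\exp\left(-ck^{q/(q-1)}\right)\]
for all $k$, all $x_1,\ldots,x_k\in U'\cap\Gamma$, and all $y_1,\ldots,y_k\in V'\cap\Gamma$.
\end{theorem}
\begin{proof}
Take $t$ from Lemma \ref{separating} and let $W=\{z:\nabla t(z)>0\}$. This set does not accumulate on $U\cup V$. So we may choose $U'$ and $V'$ such that, for all group elements $x\in U'$, $y\in V'$ and $z\in W$, one has $t(x)=0$, $t(y)=1$, and a uniform bound on the three Gromov products between $xo$, $yo$ and $zo$. Let $N(\pi)$ be the number of points of $W$ visited by a path $\pi$.

We first bound the total length of disjoint paths from below. Suppose that $\pi_1,\ldots,\pi_k$ have positive weight, go from $U'$ to $V'$, and have pairwise disjoint loop erasures. Along each loop erasure $t$ goes from $0$ to $1$, so the sum of $\nabla t$ over its points is at least $1$. By disjointness and H\"older's inequality,
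\[k\le\|\nabla t\|_q\Big(\sum_iN(\pi_i)\Big)^{1-1/q}.\]
In other words,
\begin{equation}\label{lengthbound}
\sum_iN(\pi_i)\ge ck^{q/(q-1)}.
\end{equation}

Next we fix $\theta>0$ with $e^\theta\beta<1$, and show that for $x\in U'$ and $y\in V'$
\begin{equation}\label{momentbound}
\sum_{\pi:x\to y}w(\pi)e^{\theta N(\pi)}\le C\,G(x,e)G(e,y).
\end{equation}
Paths which avoid $W$ contribute at most $G(x,y)\le CG(x,e)G(e,y)$. We cut any other path at its first and last visits to $W$, say $z$ and $z'$. If these visits are $n$ steps apart, then $N(\pi)\le n+1$. For a given $n$, by Theorem \ref{ancona}, the total weight of such paths is at most
\begin{align*}
\sum_{z,z'\in W}G(x,z)p_n(z,z')G(z',y)&\le CG(x,e)G(e,y)\sum_{z,z'\in\Gamma}G(e,z)p_n(z,z')G(z',e)\\
&=CG(x,e)G(e,y)\sum_{a,b\ge0}p_{a+n+b}(e,e)\\
&\le C\beta^nG(x,e)G(e,y).
\end{align*}
Multiplying by $e^{\theta(n+1)}$ and summing over $n$ gives \eqref{momentbound}.

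The loop erasures in each term of Fomin's identity are pairwise disjoint. Hence \eqref{lengthbound} and \eqref{momentbound} yield, for every finite $F$ containing the $x_i$ and $y_j$,
\begin{align*}
\left|\det\left(G_F(x_i,y_j)\right)\right|&\le e^{-\theta ck^{q/(q-1)}}\sum_\sigma\prod_{i=1}^k\ \sum_{\pi:x_i\to y_{\sigma(i)}}w(\pi)e^{\theta N(\pi)}\\
&\le e^{-\theta ck^{q/(q-1)}}\,k!\,C^k\prod_{i=1}^kG(x_i,e)G(e,y_i).
\end{align*}
The theorem follows on letting $F$ increase to $\Gamma$.
\end{proof}

\part{Random walks without dimension drop\label{equalitypart}}

In this part we assume that $h=\ell v$, and translate Theorems \ref{ancona} and \ref{determinanttheorem} into statements about $X$ alone.

The first step is to compare the Green function with the distance. For symmetric walks this is due to Blach\`ere, Ha\"issinsky and Mathieu \cite{bhm2}, and related statements without symmetry appear in \cite{gmm} and \cite{gekhtman-tiozzo}. We include a proof which fits our hypotheses. Like the Furstenberg type formula of \cite{clp}, it uses the stationarity of the increments of a horofunction along the walk. The second step, the identification of the boundary values of $\Theta$, corresponds to the comparison of currents in \cite{kt}.

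\section{The Green function in the case of equality}

\begin{lemma}[Green function and distance]\label{greenlemma}
If $h=\ell v$ then the function $\varphi(g)=v|g|+\log G(e,g)$ is bounded.
\end{lemma}
\begin{proof}
Let $\lambda$ be a Patterson--Sullivan measure. For large $R$ one has the shadow estimates
\begin{equation}\label{shadows}
\lambda(O_R(g))\approx e^{-v|g|},\qquad\nu(O_R(g))\approx G(e,g).
\end{equation}
The first is in \cite{coornaert}. The second holds because $K(g,\cdot)\approx1/G(e,g)$ on $O_R(g)$, while $g\nu(O_R(g))\ge1/2$ since $\nu$ has no atoms.

In particular both measures are doubling. So at $\nu$-almost every $\xi$, the ratio of the $\lambda$-measure to the $\nu$-measure of shrinking balls has a finite limit. By \eqref{shadows}, near the ray $[o,\xi)$ the function $\varphi$ then either stays bounded or tends to $+\infty$.

Let $(Z_n)_{n\in\Z}$ be the two-sided walk with $Z_0=e$, and let $\xi^-,\xi^+$ be its limit points. The function
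\begin{equation}\label{cocycle}
\kappa(g,\xi)=\log K(g,\xi)+vb_\xi(go)
\end{equation}
satisfies $\kappa(gg',\xi)=\kappa(g,\xi)+\kappa(g',g^{-1}\xi)$. Hence the $\kappa(Z_n,\xi^+)$ are the Birkhoff sums of a bounded function for the shift on increments.

Call $n\ge0$ a good time if $(\xi^-|\xi^+)_{Z_no}\le R$. For large $R$ these are the times at which the shift visits an event of positive probability. At good times $Z_no$ remains at bounded distance from $[o,\xi^+)$, and so $\kappa(Z_n,\xi^+)=-\varphi(Z_n)+O(1)$.

By \cite{bhm1} one has $-\frac1n\log G(e,Z_n)\to h$ almost surely, so that $\varphi(Z_n)=o(n)$. By a theorem of Kesten \cite{kesten}, Birkhoff sums which tend to $-\infty$ almost surely do so at least linearly. Applying this to the induced transformation, we see that $\varphi(Z_n)$ cannot tend to $+\infty$ along good times. Thus, almost surely, $\varphi$ is bounded on every neighborhood of $[o,\xi^+)$ of finite radius.

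Now take $g$ with $|g|$ large, and $r$ with $p_r(e,g)>0$. Consider the event
\[Z_r=g,\qquad\xi^+\in O_R(g),\qquad g^{-1}\xi^-\in O_R(g^{-1}).\]
For a large $R$ independent of $g$ it has probability at least $p_r(e,g)/4$, because the distributions of $\xi^\pm$ have no atoms. On this event a geodesic from $\xi^-$ to $\xi^+$ passes uniformly close to $o$ and then to $go$.

By ergodicity, almost surely there are arbitrarily large $n$ such that $[o,\xi^+)$ passes uniformly close to $Z_no$ and then to $Z_ngo$. For such $n$, Theorem \ref{ancona} gives $\varphi(g)=\varphi(Z_ng)-\varphi(Z_n)+O(1)$. A single typical trajectory works for all $g$, so $\varphi$ is bounded.
\end{proof}

\begin{lemma}[Boundary values]\label{boundarylemma}
Suppose that $h=\ell v$. There is a positive continuous function $f$ on $\partial X$ with the following property. For each $\xi\in\partial X$ there are a sequence $x_n\to\xi$ in $\Gamma$ and a number $a(\xi)\in[1/C,C]$ such that, for all $\eta\ne\xi$,
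\[\lim_{n\to\infty}\lim_{y\to\eta}\Theta(x_n,y)=\lim_{n\to\infty}\frac{K(x_n,\eta)}{G(x_n,e)}=\frac{a(\xi)}{f(\eta)}\,e^{2v(\xi|\eta)}.\]
\end{lemma}
\begin{proof}
By Lemma \ref{greenlemma}, the continuous cocycle \eqref{cocycle} is bounded. The action on $\partial X$ is minimal, so we may apply the Gottschalk--Hedlund theorem (its usual proof, which shows that a minimal set of the skew product is a graph, works for any group). We obtain a positive continuous $f$ with
\[K(x,\eta)=\frac{f(x^{-1}\eta)}{f(\eta)}\,e^{-vb_\eta(xo)}.\]

Choose $x_n\to\xi$ so that $x_n^{-1}$ converges to a boundary point $\zeta$ and $G(x_n,e)e^{v|x_n|}$ converges. The second limit lies in $[1/C,C]$ by Lemma \ref{greenlemma}. For every $\eta\neq\xi$ one has $x_n^{-1}\eta\to\zeta$, and the claim follows from \eqref{productlimit}.
\end{proof}

\section{Geometric consequences}

\begin{theorem}[Necessary conditions for equality]\label{criterion}
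Suppose that some finitely supported non-degenerate walk on $\Gamma$ satisfies $h=\ell v$. Then the following holds, for any choice of base point.
\begin{enumerate}
\item Given $q>\max(1,Q)$ and disjoint compact sets $U,V\subset\partial X$, there is $c>0$ such that
\[\left|\det\left(e^{2v(\xi_i|\eta_j)}\right)\right|\le\exp\left(-ck^{q/(q-1)}\right)\]
for all large $k$, all $\xi_1,\ldots,\xi_k\in U$, and all $\eta_1,\ldots,\eta_k\in V$.
\item There are $c,C>0$ with the following property. If two geodesic lines through a point $p$ have endpoints $\xi,\eta$ and $\xi',\eta'$, and both $(\xi|\xi')_p$ and $(\eta|\eta')_p$ are at least $T\ge C$, then
\[(\xi|\eta')_p\le Ce^{-cT}.\]
\end{enumerate}
\end{theorem}
\begin{proof}
In Theorem \ref{determinanttheorem} let $y_j\to\eta_j$, and then let $x_i\to\xi_i$ as in Lemma \ref{boundarylemma}. The factors $a(\xi_i)$ and $f(\eta_j)$ change the determinant by a factor of at most $C^k$. Since $\log(C^kk!)=o(k^{q/(q-1)})$, this proves the first statement.

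For the second, take $x,x',y,y'\in\Gamma$ close to $\xi,\xi',\eta,\eta'$. By hyperbolicity, the segments $[xo,x'o]$ and $[yo,y'o]$ are at distance at least $2T-C$. We pass to the limit in the second part of Theorem \ref{ancona}, where the factors $a$ and $f$ cancel, and obtain
\[\left|(\xi|\eta')+(\xi'|\eta)-(\xi|\eta)-(\xi'|\eta')\right|\le Ce^{-cT}.\]
The left side does not depend on the base point. At $p$ its last two terms vanish and its first two are non-negative.
\end{proof}

\part{Dimension drop on polyhedral complexes\label{polyhedralpart}}

From now on $X$ is a polyhedral complex of dimension $d\ge2$, whose cells are either all Euclidean or all hyperbolic convex polytopes, and $\Gamma$ permutes the cells. We keep the assumptions that $X$ is proper, CAT(0) and Gromov hyperbolic. If the cells are hyperbolic then $X$ is in fact CAT($-1$). We also assume that $X$ is geodesically complete, which means that it has no free faces. Our reference for these notions is \cite[Chapters I.7 and II.5]{bh}.

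\section{Main result}

The link of a cell is the set of unit vectors normal to it at an interior point, with its piecewise spherical length metric. We call a link \emph{long} if one of its connected components has diameter larger than $\pi$. For example, the link of a cone point of a surface is long when the cone angle exceeds $2\pi$.

A \emph{wall} in $\Gamma$ consists of a subgroup $H$ and a set $D=HD\subset\Gamma$ with two properties. For each $s\in\Gamma$, the set $D\setminus Ds$ is a finite union of $H$-orbits. And each of $D$ and $\Gamma\setminus D$ contains all the elements near some boundary point. If $X$ is a right-angled hyperbolic building, one obtains a wall by letting $D$ be the set of $g$ such that $go$ lies on a given side of one of the geometric walls of $X$.

\begin{theorem}[Dimension drop on polyhedral complexes]\label{maintheorem}
Suppose that one of the following holds:
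\begin{enumerate}
\item $X$ has a long link;
\item the cells of $X$ are Euclidean;
\item $X$ contains an isometric copy of $\HH^n$, where $n\ge2$ and $n>Q$;
\item $X$ is a hyperbolic building and $\Gamma$ has a wall.
\end{enumerate}
Then $h<\ell v$ for every finitely supported non-degenerate random walk on $\Gamma$. Consequently $\dim(\nu)<\dim(\partial X)$ for every visual metric, and $\nu$ is singular with respect to the Patterson--Sullivan measure.
\end{theorem}
\begin{proof}
We use four propositions, which are proved in the sections below. Suppose that $h=\ell v$, and recall that none of these three numbers depends on the base point.

In the first case, Proposition \ref{linkproposition} provides minors of order $k+1$ whose absolute value is at least $\exp(-Ck\log k)$. Since $Q$ is finite, this contradicts the first part of Theorem \ref{criterion}.

In the second case, Proposition \ref{flatproposition} contradicts the second part of Theorem \ref{criterion}.

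In the third case, Proposition \ref{subspaceproposition} provides minors of arbitrarily large order $k$ which are at least $\exp(-Ck^{n/(n-1)}\log k)$. This contradicts the first part of Theorem \ref{criterion} for any $q$ with $\max(1,Q)<q<n$.

The fourth case is Proposition \ref{buildingproposition}.
\end{proof}

\begin{corollary}[Polyhedral manifolds]\label{manifoldcorollary}
Let $M$ be a closed manifold of dimension at least two, with a locally CAT(0) piecewise Euclidean or piecewise hyperbolic metric and hyperbolic fundamental group. Then every finitely supported non-degenerate random walk on $\pi_1(M)$ has dimension drop on the universal cover of $M$.
\end{corollary}
\begin{proof}
The universal cover $X$ is geodesically complete by \cite[Proposition II.5.12]{bh}. By the theorem, we may assume that the cells are hyperbolic and that no link is long.

All links are CAT(1), and those of positive dimension are connected. The one-dimensional links are therefore circles of length $2\pi$. By induction, a link of higher dimension is a closed Riemannian manifold of curvature one. Having no closed geodesic shorter than $2\pi$, it is a round sphere. Thus $X=\HH^d$ and $Q=d-1$, so the third case applies.
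\end{proof}

\section{Long links}

\begin{proposition}[Triangular minors]\label{linkproposition}
Let $o$ be an interior point of a cell with a long link. There are disjoint compact sets $U,V\subset\partial X$ and, for every $k$, points $\xi_0,\ldots,\xi_k\in U$ and $\eta_0,\ldots,\eta_k\in V$ such that
\[\left|\det\left(e^{2v(\xi_i|\eta_j)}\right)\right|\ge\left(\frac{c}{k^2}\right)^k.\]
\end{proposition}
\begin{proof}
Let $L$ be the link. By hypothesis there is an isometric embedding $\gamma:[0,\pi+\delta]\to L$ for some $\delta\in(0,1)$. By \cite[Theorem I.7.39]{bh}, a small closed ball of radius $r$ about $o$ is isometric to a ball about the vertex of the Euclidean or hyperbolic cone over the space of directions at $o$. In it, the angle between the directions $\gamma(s)$ and $\gamma(s')$ is $\min(\pi,|s-s'|)$.

Let $U$ be the set of endpoints of the rays from $o$ with initial direction in $\gamma([0,\delta])$. Define $V$ in the same way from $\gamma([\pi,\pi+\delta])$. These sets are compact and disjoint. By geodesic completeness we may choose rays $[o,\xi_i)$ and $[o,\eta_j)$ with initial directions $\gamma(i\delta/k)$ and $\gamma(\pi+j\delta/k)$. Put $M_{ij}=e^{2v(\xi_i|\eta_j)}$.

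If $j\ge i$, the two rays meet at angle $\pi$ and form a geodesic line. Hence $M_{ij}=1$.

If $j=i-1$, they meet at angle $\pi-\delta/k$. By the law of cosines, their points at distance $r$ from $o$ are at distance at most $2r-ck^{-2}$ from each other. Hence \eqref{monotone} gives $M_{i,i-1}\ge1+ck^{-2}$.

Subtract the row $i=0$, which consists of ones, from all the other rows, and expand along the column $j=k$. What remains is a triangular matrix, and therefore
\[|\det M|=\prod_{i=1}^k(M_{i,i-1}-1)\ge(ck^{-2})^k.\qedhere\]
\end{proof}

\section{Euclidean cells}

In a piecewise Euclidean complex, geodesics diverge only linearly for as long as they cross the same cells. To find geodesics which do so for a long time we use the Liouville measure of Ballmann and Brin \cite{ballmann-brin}.

\begin{proposition}[Slowly diverging geodesics]\label{flatproposition}
Suppose that the cells of $X$ are Euclidean. For all large $N$ there are two geodesic lines through a point $p$, with endpoints $\xi,\eta$ and $\xi',\eta'$, such that
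\[(\xi|\xi')_p\ge cN,\qquad(\eta|\eta')_p\ge cN,\qquad(\xi|\eta')_p\ge cN^{-8}.\]
\end{proposition}
\begin{proof}
Consider the unit vectors $u$ which are based at an interior point $x$ of a $(d-1)$-cell and point into an adjacent $d$-cell. Give them the measure $\sin\alpha\,dx\,du$, where $\alpha$ is the angle between $u$ and the $(d-1)$-cell.

We define a Markov chain on these vectors. Follow the straight chord in the direction $u$ until it leaves the $d$-cell, which almost surely happens through the interior of a facet. Then choose uniformly one of the other $d$-cells containing this facet, and continue straight into it. There is such a cell because $X$ has no free faces. The chords of a trajectory form a local geodesic, and hence a geodesic.

Crossing a convex cell preserves the measure, as it does for billiards, and the choice of the next cell is doubly stochastic. So the measure is invariant. Its quotient by $\Gamma$, with the usual weights for stabilizers, is finite, and we normalize it to obtain a stationary chain on the quotient.

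Take $2N+1$ consecutive chords. By the ergodic theorem there is $c>0$ such that, for large $N$ and with probability at least $3/4$, the first $N$ chords and the last $N$ chords each have total length at least $cN$, and the middle chord has length at least $c$.

Call a crossing of a facet bad if it occurs within distance $\delta$ of the boundary of the facet, or at an angle less than $\delta$. Each crossing is bad with probability at most $C\delta$. Taking $\delta$ to be a small multiple of $1/N$, we find a trajectory with the lengths above and with no bad crossing, including at its two ends.

Lay out its cells one after another in $\R^d$, so that the trajectory becomes a straight segment of length $O(N)$. Let $p$ be the midpoint of the middle chord, and rotate the segment about $p$ by the angle $\theta=N^{-4}$. Its intersection with the hyperplane of each crossed facet moves by $O(N\theta/\delta)=O(N^{-2})$, which is less than $\delta$. So the rotated line crosses the same facets, in the same sense. Since the cells are convex, it defines a second geodesic segment of $X$ through $p$, whose endpoints are within distance $1$ of those of the first.

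Extend both segments to geodesic lines. The first two inequalities follow from \eqref{monotone}. For the third, let $r=c/4$. The points at distance $r$ from $p$ on $[p,\xi)$ and $[p,\eta')$ lie in the middle cell, at distance at most $2r\cos(\theta/2)$ from each other. Hence $(\xi|\eta')_p\ge r(1-\cos(\theta/2))$.
\end{proof}

\section{Hyperbolic subspaces}

Suppose that $X$ contains an isometric copy of $\HH^n$ with $n\ge2$, choose $o$ in it, and put $m=n-1$. Counting orbit points near this copy shows that $v\ge m$. In the upper half-space model one has
\begin{equation}\label{roundkernel}
e^{2v(\xi|\eta)}=u(\xi)u(\eta)\,|\xi-\eta|^{-2v},\qquad\xi,\eta\in\R^m,
\end{equation}
where $u$ is positive and continuous.

For $x=(x_1,x')\in\R\times\R^{m-1}$ let $x^*=(-x_1,x')$ and $e_x(\tau,\omega)=e^{-\tau x_1+i\omega\cdot x'}$. The classical formula for the Laplace transform on the light cone (see \cite[Chapter VII]{faraut-koranyi}) states that, for $x_1,y_1>0$,
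\begin{equation}\label{laplace}
|x-y^*|^{-2v}=c\int_{\tau>|\omega|}e_x\,\overline{e_y}\,(\tau^2-|\omega|^2)^{v-m/2}\,d\tau\,d\omega.
\end{equation}
For $m=1$ this is Euler's integral. It expresses the well-known reflection positivity of Riesz kernels (compare \cite{frank-lieb}).

\begin{proposition}[Minors on a round sphere]\label{subspaceproposition}
There are disjoint compact sets $U,V\subset\partial\HH^n$ and, for $k=N^m$ with $N\ge2$, points $\xi_1,\ldots,\xi_k\in U$ and $\eta_1,\ldots,\eta_k\in V$ such that
\[\det\left(e^{2v(\xi_i|\eta_j)}\right)\ge\exp\left(-Ck^{n/(n-1)}\log k\right).\]
\end{proposition}
\begin{proof}
Let $U=[1,2]\times[0,1]^{m-1}$ and $V=U^*$. Let the $\xi_i$ be the points of the grid $(1,0,\ldots,0)+\frac1N\{0,\ldots,N-1\}^m$, and let $\eta_i=\xi_i^*$. By \eqref{roundkernel}, it suffices to show that all eigenvalues of the symmetric matrix $M=(|\xi_i-\xi_j^*|^{-2v})$ are at least $\exp(-CN\log N)$.

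Restrict the integral in \eqref{laplace} to the box $B=[m,m+1]\times[0,1]^{m-1}$. For $a\in\R^k$ this gives
\[\langle Ma,a\rangle\ge c\int_B\left|P\left(e^{-\tau/N},e^{i\omega_1/N},\ldots,e^{i\omega_{m-1}/N}\right)\right|^2d\tau\,d\omega,\]
where $P$ is the polynomial of degree less than $N$ in each variable whose coefficients are the $a_i$.

Let $(\tau,\omega)$ range over any grid of $N^m$ points with mesh $1/N$ in $B$. Each argument of $P$ then takes $N$ values in the closed unit disk, at mutual distances at least $cN^{-2}$. By Lagrange interpolation, $\|a\|$ is at most $\exp(CN\log N)$ times the largest value of $|P|$ on the grid. Squaring and averaging over the translates of the grid gives $\langle Ma,a\rangle\ge\exp(-CN\log N)\|a\|^2$.
\end{proof}

\section{Buildings with walls}

Finally, let $X$ be a hyperbolic building, whose apartments are copies of $\HH^d$. Fix a chamber $\sigma$, an apartment $A\supset\sigma$, and a base point $o$ in the interior of $\sigma$. The retraction $\rho:X\to A$ centered at $\sigma$ is $1$-Lipschitz. It restricts to an isometry on each apartment containing $\sigma$, and these apartments cover $X$. In particular it preserves distances from points of $\sigma$, and it extends continuously to the boundary.

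Suppose that the geodesic from $\xi$ to $\eta$ crosses the interior of $\sigma$. The convex functions $b_\xi+b_\eta$ and $b_{\rho\xi}+b_{\rho\eta}$ agree on $\sigma$, and the first has a minimum in the interior of $\sigma$. Hence
\begin{equation}\label{retraction}
(\xi|\eta)=(\rho\xi|\rho\eta).
\end{equation}

The conformal dimension of a building can be arbitrarily large, so here we replace Theorem \ref{determinanttheorem} by von Neumann dimension, following \cite{kt} and \cite{bogachev}. Those articles conclude using the injectivity of the integral operator with kernel $e^{2v(\xi|\eta)}$. In a thick building this kernel factors through $\rho$, and we use a trace estimate instead.

\begin{proposition}[Dimension drop on buildings]\label{buildingproposition}
If $X$ is a hyperbolic building and $\Gamma$ has a wall, then $h<\ell v$.
\end{proposition}
\begin{proof}
Suppose that $h=\ell v$, and put $\lambda=f^{-1}\nu$ with $f$ as in Lemma \ref{boundarylemma}.

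We begin by checking that $\rho_*\lambda$ has no atoms. Fix a large $R$. Let $\xi\in\partial X$ and $x\in[o,\xi)$. In an apartment containing $\sigma$ and $x$, move a distance $R+1$ from $x$ orthogonally to $[o,x]$, arriving at a point $z$. Then $\rho(z)$ is at distance $R+1$ from $[o,\rho\xi)$, so $O_R(z)$ misses the fiber $\rho^{-1}(\rho\xi)$. Since $\lambda$ is doubling, this shadow carries a fixed proportion of the measure of a ball about $\xi$ of comparable radius. Letting $x\to\xi$, we see that the fiber has no density points, and so it is null.

Next we position the wall. Choose a geodesic of $A$ through $o$, and coordinates on $\partial A$ in which its endpoints are $\pm(1,0,\ldots,0)$. Let $U,V\subset\partial X$ be small open neighborhoods of these endpoints. We take them so that every geodesic from $V$ to $U$ crosses the interior of $\sigma$, and so that $\rho(\overline U)$ and $\rho(\overline V)$ are compact subsets of $\{x_1>0\}$ and $\{x_1<0\}$ respectively.

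Let $\Omega^+$ (respectively $\Omega^-$) be the open set of boundary points near which all elements belong to $D$ (respectively $\Gamma\setminus D$). Translating the wall by a high power of a suitable loxodromic element, we may assume that $\partial X\setminus\Omega^-\subset U$. Then $\Omega^+\subset U$ and $V\subset\Omega^-$.

The limit set of $H$ is accumulated both by $D$ and by its complement. It is thus disjoint from $\Omega^+$, on which $H$ acts properly discontinuously. From now on all measures are restricted to $\Omega^+$. The measure $\Lambda=\sum_{g\in H}g\lambda$ is locally finite and $H$-invariant, and $\chi=d\lambda/d\Lambda$ satisfies $\sum_{g\in H}\chi\circ g=1$. We identify measures with their densities with respect to $\Lambda$.

Let $E=\bigcup_{s\in S}(D\setminus Ds)$, which is a finite union of $H$-orbits. Let $\mathcal M\subset L^2(\Lambda)$ be the closed span of the measures $z\nu$ with $z\in E$. The map $\phi\mapsto(\chi^{1/2}\cdot\phi\circ g)_{g\in H}$ embeds $L^2(\Lambda)$ isometrically and equivariantly in $\ell^2(H)\otimes L^2(\Lambda)$. As $\mathcal M$ is generated by finitely many vectors, its von Neumann dimension over $H$ is finite (see \cite[Chapter 1]{lueck}). By the definition of this dimension as a trace,
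\begin{equation}\label{trace}
\sum_j\int\chi\,|\phi_j|^2\,d\Lambda<\infty\quad\text{for every orthonormal sequence }(\phi_j)\text{ in }\mathcal M.
\end{equation}

We now show that $\mathcal M$ is too large for \eqref{trace} to hold. A trajectory which starts at $x\notin D$ and converges to a point of $\Omega^+$ must visit $E$. By the strong Markov property, $x\nu$ is a combination of the $z\nu$, $z\in E$, with non-negative coefficients whose sum is at most one. These vectors have bounded norms, so $x\nu\in\mathcal M$.

Given $\xi\in V$, take $x_n\to\xi$ as in Lemma \ref{boundarylemma}. By Theorem \ref{ancona}, the functions $K(x_n,\cdot)/G(x_n,e)$ are uniformly bounded on $U$. Dominated convergence gives $e^{2v(\xi|\cdot)}\lambda\in\mathcal M$. By \eqref{roundkernel} and \eqref{retraction}, it follows that $(\psi\circ\rho)\lambda\in\mathcal M$ for each of the functions
\[\psi(y)=u(y)\,|\xi-y|^{-2v},\qquad\xi\in V\cap\partial A.\]

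These functions span a dense subspace of $C(\rho(\overline U))$. Indeed, suppose that a signed measure $\zeta$ on $\rho(\overline U)$ annihilates $|\xi-\cdot|^{-2v}$ for an open set of $\xi$. By analyticity it does so for all $\xi$ with $\xi_1<0$. Integrating \eqref{laplace} against $\zeta\times\zeta$, we see that the entire function $\int e_y\,d\zeta(y)$ vanishes on the light cone, and hence $\zeta=0$.

Consequently $(\psi\circ\rho)\lambda\in\mathcal M$ for all $\psi\in L^2(\rho_*(\chi\lambda))$, and the map $\psi\mapsto(\psi\circ\rho)\lambda$ is an isometry. The finite measure $\rho_*(\chi\lambda)$ has no atoms, so it admits an infinite orthogonal sequence of functions with values $\pm1$. After normalization, their images form an orthonormal sequence in $\mathcal M$ for which all the terms in \eqref{trace} are equal and positive. This is a contradiction.
\end{proof}

\end{document}
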